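\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem*{structure}{Structure of the paper}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\lin}{span}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\fourier}{\mathscr{F}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Maximal Riesz transforms and Carleson's theorem]{Maximal Riesz transforms of large order and the failure of Carleson's theorem \\ in infinite dimensions}
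\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Riesz transform, spherical partial sums, Wiener chaos, dimension-free estimate}
\subjclass[2020]{42B08, 42B20, 42B25}

\begin{abstract}
We prove that the best dimension-free constant in the $L^2$ estimate of the maximal Riesz transform of order $n$ by the Riesz transform itself is comparable to $\log(n+1)$. The lower bound holds because the Rademacher--Menshov inequality is sharp for spherical partial Fourier integrals in high dimensions. It follows that Carleson's theorem has no dimension-free version for spherical summation, even in the weak-type form. It also follows that spherical partial sums of a square-integrable function on the infinite-dimensional torus, and the Wiener chaos expansion of a square-integrable random variable, may diverge almost everywhere.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how the dimension-free $L^2$ estimate for maximal Riesz transforms depends on their order, and we show that the same mechanism makes Carleson's theorem fail in infinite dimensions. Let $P \ne 0$ be a homogeneous harmonic polynomial of degree $n \ge 1$ on $\R^d$, $d \ge 2$. For a Schwartz function $f$ put
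\[
 R_s^{(P)} f(x) = \frac{\Gamma(\frac{d+n}{2})}{\pi^{d/2}\Gamma(\frac n2)} \int_{|y| > s} \frac{P(y)}{|y|^{d+n}} \, f(x-y)\,dy .
\]
The Riesz transform is $R^{(P)} f = \lim_{s \to 0^+} R_s^{(P)} f$, and its maximal version is $R_*^{(P)} f = \sup_{s > 0} |R_s^{(P)} f|$. The inequality
\begin{equation}\label{eq:riesz}
 \|R_*^{(P)} f\|_p \le K \|R^{(P)} f\|_p , \qquad p \in (1, \infty),
\end{equation}
is due to Mateu, Orobitg, P\'erez and Verdera~\cite{mopv,mov,mv}. After the first-order results of~\cite{kw,lmz}, Kucharski, Wr\'obel and Zienkiewicz~\cite{kwz} showed that $K$ can be taken to depend only on $n$ and $p$. Kucharski and Kwa\'snicki~\cite{kk} gave a short proof of this fact.

When $p = 2$, a single truncation is insensitive to the order as well: Kucharski, Kwa\'snicki and Wr\'obel~\cite{kkw} proved that $\|R_s^{(P)} f\|_2 \le \|R^{(P)} f\|_2$. One may therefore expect~\eqref{eq:riesz} to hold on $L^2$ with an absolute constant. This is false. Let $K_n$ be the least $K$ for which~\eqref{eq:riesz} holds with $p = 2$ for all $d \ge 2$, all $P$ of degree $n$ and all Schwartz functions $f$.

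\begin{theorem}\label{thm:riesz}
There are absolute constants $c, C > 0$ such that for every $n \ge 1$,
\[
 c \log(n+1) \le K_n \le C \log(n+1) .
\]
\end{theorem}

The upper bound follows from a standard Mellin transform argument. The lower bound is tied to a classical problem. By Bochner's relation (see Proposition~2.1 in~\cite{kkw}),
\begin{equation}\label{eq:symbol}
\begin{gathered}
 \fourier[R_s^{(P)} f](\xi) = m_{d,n}(2\pi s|\xi|) \, \fourier[R^{(P)} f](\xi), \\
 m_{d,n}(r) = \frac{2^{d/2}\Gamma(\frac{d+n}{2})}{\Gamma(\frac n2)} \int_r^\infty t^{-d/2} J_{d/2+n-1}(t)\,dt ,
\end{gathered}
\end{equation}
and for large $n$ and $d$ this symbol resembles the indicator function of a ball. We are thus led to the spherical partial Fourier integrals and their maximal function,
\[
 S_R f(x) = \int_{|\xi| < R} \fourier f(\xi) e^{2\pi i x \cdot \xi}\,d\xi , \qquad S_* f = \sup_{R > 0} |S_R f| .
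\]
The operator $S_*$ is bounded on $L^2(\R)$ by the Carleson--Hunt theorem~\cite{carleson,hunt}. For $d \ge 2$ the almost everywhere convergence of $S_R f$ for $f \in L^2(\R^d)$ is a well-known open problem. Convergence is known for radial functions~\cite{kanjin,prestini}, along lacunary radii~\cite{crv}, and under a logarithmic smoothness condition~\cite{cs}. We show that no bound can be uniform in $d$.

\begin{theorem}\label{thm:carleson}
There is an absolute constant $c > 0$ such that for every $d \ge 2$,
\[
 \|S_*\|_{L^2(\R^d) \to L^2(\R^d)} \ge c \log d , \qquad \|S_*\|_{L^2(\R^d) \to L^{2,\infty}(\R^d)} \ge c \sqrt{\log d} .
\]
\end{theorem}

We do not decide whether these norms are finite for a fixed $d \ge 2$. In infinite dimensions, however, the convergence problem is settled in the negative. For $f \in L^2(\T^\infty)$ let $\Sigma_m f$ be the part of the Fourier series of $f$ with frequencies $\nu$ satisfying $\nu_1^2 + \nu_2^2 + \ldots \le m$. Let $\gamma_\infty$ be the product of standard Gaussian measures on $\R^\infty$. For $f \in L^2(\gamma_\infty)$ let $\Pi_m f$ be the orthogonal projection of $f$ onto the closure of the space of polynomials of degree at most $m$. This is the $m$th partial sum of the Wiener chaos expansion of $f$.

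\begin{theorem}\label{thm:divergence}
\textup{(a)} There is $f \in L^2(\T^\infty)$ such that $\limsup_{m \to \infty} |\Sigma_m f| = \infty$ almost everywhere.

\textup{(b)} There is $f \in L^2(\gamma_\infty)$ such that $\limsup_{m \to \infty} |\Pi_m f| = \infty$ almost surely.
\end{theorem}

In contrast, both expansions are Abel summable almost everywhere, by Stein's maximal theorem for symmetric diffusion semigroups~\cite{stein:topics}. We are not aware of earlier $L^2$ lower bounds that grow with $n$ in Theorem~\ref{thm:riesz} or with $d$ in Theorem~\ref{thm:carleson}, nor of earlier examples as in Theorem~\ref{thm:divergence}.

All three theorems rest on one construction. By the Rademacher--Menshov inequality (see~\cite{ks}), the maximal partial sum of $M \ge 2$ orthogonal functions has $L^2$ norm at most $C \log M$ times the norm of their sum. We attain this bound with functions whose spectra lie in $M$ consecutive spherical shells. For Theorem~\ref{thm:riesz} it is essential that the relative gaps between the shells are only polynomially small.

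\begin{proposition}\label{prop:main}
For every sufficiently large integer $N$ there is $\Lambda \in [1, N^C]$ with the following property. Let $M = 4N+1$ and $d \ge N^3$, and let $\mathscr H$ be the space of $f \in L^2(\R^d)$ such that $\fourier f$ vanishes outside
\[
 \bigcup_{k=1}^M \bigl\{ \zeta \in \R^d : \bigl| |\zeta|^2 - \Lambda - k \bigr| \le \tfrac14 \bigr\} .
\]
Put $R_k = (\Lambda + k + \frac12)^{1/2}$ and $\mathscr S f = \max_{1 \le k \le M} |S_{R_k} f|$. Then
\[
 \|\mathscr S\|_{\mathscr H \to L^2} \ge c \log N , \qquad \|\mathscr S\|_{\mathscr H \to L^{2,\infty}} \ge c \sqrt{\log N} .
\]
Here $c, C > 0$ are absolute constants.
\end{proposition}

For large $d$, Theorem~\ref{thm:carleson} follows on taking $N = \lfloor d^{1/3} \rfloor$. For the remaining $d$ it suffices to note that $S_* f \ge |f|$ almost everywhere.

Let us describe the proof of Proposition~\ref{prop:main}. A small cap of a large sphere is close to a paraboloid, so we may work with solutions $V_l(z,t)$ of the free Schr\"odinger equation. We arrange that near the $\kappa$th of $2N+1$ equally spaced times, the sequence $l \mapsto V_l(z,t)$ correlates with a geometric progression more strongly for $l > \kappa$ than for $l < \kappa$. Summation against $1/(l - \kappa)$ then produces $\log N$, as in Menshov's example based on the Hilbert matrix.

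The difficulty is to make the position $\kappa$ of the jump move with time. For this we borrow the lattice codes of Gottesman, Kitaev and Preskill~\cite{gkp} from quantum error correction; their high-dimensional versions were studied by Harrington and Preskill~\cite{hp}. Such a code turns a function $\psi$ on $\Fq^2$ into a solution on $\R^D$. For large times this solution displays the values of $\psi$ on disjoint sets, and for small times it displays the values of the finite Fourier transform of $\psi$. When $D$ is of order $\log q$, the ratio of the two time scales is an \emph{absolute constant}. We call this device a switch. A tensor product of suitably delayed switches moves the jump as required.

\begin{notation}
We write $e(t) = e^{2\pi i t}$ and $\fourier f(\xi) = \int e(-\xi \cdot x) f(x)\,dx$. Functions are complex-valued, $\langle f, g \rangle = \int f \bar g$, and $\|f\|_{2,\infty} = \sup_{y > 0} y \, |\{|f| > y\}|^{1/2}$. The Schr\"odinger group $U_t$ is the Fourier multiplier with symbol $e(-t|\xi|^2/2)$.

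The letters $c$ and $C$ stand for positive absolute constants, which may differ between occurrences. Constants implicit in $O(\cdot)$ are absolute too, and $N$ always exceeds a large absolute constant.

For a complex number $a$ and real $\theta$ we put $a^{[\theta]} = a |a|^{i\theta}$, with $0^{[\theta]} = 0$. The parameter $\theta$ is needed only for weak-type bounds. A reader interested only in Theorem~\ref{thm:riesz} may take $\theta = 0$.
\end{notation}

\begin{structure}
Section~\ref{sec:switch} contains the construction of a switch, and Section~\ref{sec:main} the proof of Proposition~\ref{prop:main}. Theorems~\ref{thm:riesz} and~\ref{thm:divergence} are deduced in Sections~\ref{sec:riesz} and~\ref{sec:divergence}. A general criterion for weak-type lower bounds is proved in Appendix~\ref{sec:weak}.
\end{structure}

\section{A switch for the Schr\"odinger evolution}
\label{sec:switch}

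\subsection{A finite model}

For a prime $q$ and a function $\psi$ on $\Fq^2$, let
\[
 \check\psi(v) = \frac1q \sum_{u \in \Fq^2} \psi(u) \, e(u \cdot v / q) .
\]
This transform is unitary on $\ell^2(\Fq^2)$. The next lemma discretises the familiar example of a truncated function $|x|^{-1}$, which is used to test maximal directional Hilbert transforms in the plane.

\begin{lemma}\label{lem:finite}
There are a prime $q \in [N^3, N^C]$, nonnegative unit vectors $g, h \in \ell^2(\Fq^2)$ and real functions $\alpha, \beta$ on $\Fq^2$ with the following property. If
\[
 \psi_s(u) = g(u) \, e(s\alpha(u)) , \qquad \mu(s) = \sum_{v \in \Fq^2} \check\psi_s(v) \, h(v) \, e(-s\beta(v)) , \qquad s \in \Z,
\]
then $|\mu(s)| \le 1$ for all $s$, and
\begin{equation}\label{eq:jump}
 \re\bigl(\mu(s) - \mu(-s)\bigr) \ge \tfrac16 , \qquad s = 1, \ldots, N-1 .
\end{equation}
\end{lemma}

\begin{proof}
Consider the two trapezoids in $\R^2$ formed by the points $x = (r\alpha, r)$ and $y = (-\varrho, \varrho\beta)$, where $r, \varrho \in [N^{-2}, N^2]$ and $\alpha, \beta \in [0,1]$. We regard $\alpha$ as a function of $x$ and $\beta$ as a function of $y$. Put
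\[
 g_0(x) = (4 \log N)^{-1/2} r^{-1} , \qquad h_0(y) = (4 \log N)^{-1/2} \varrho^{-1} ,
\]
and extend all four functions by zero. Since $dx = r\,dr\,d\alpha$ and $dy = \varrho\,d\varrho\,d\beta$, we have $\|g_0\|_2 = \|h_0\|_2 = 1$. Moreover, $x \cdot y = -r\varrho(\alpha - \beta)$. Integrating over $\alpha, \beta$ and substituting $t = r\varrho$, we get
\begin{align*}
 \mu_0(s) & := \iint g_0(x) h_0(y) \, e\bigl(s(\alpha - \beta) + x \cdot y\bigr) \,dx\,dy \\
 & \phantom{:}= \int_0^\infty \Bigl(1 - \frac{|\log t|}{4 \log N}\Bigr)_+ \frac{\sin^2 \pi(t-s)}{\pi^2 (t-s)^2} \, dt .
\end{align*}
Let $1 \le s \le N-1$. The interval $|t - s| \le \frac12$ alone gives $\mu_0(s) \ge 3/\pi^2$, while $\mu_0(-s) \le \int_1^\infty (\pi t)^{-2} dt = 1/\pi^2$. Hence $\mu_0(s) - \mu_0(-s) > \frac15$.

Let $q > 4N^4$ be a prime, and identify $\Fq$ with the integers in $(-\frac q2, \frac q2)$. Define $g, h, \alpha, \beta$ on $\Fq^2$ by sampling $g_0, h_0, \alpha, \beta$ at the points $q^{-1/2} u$, and then normalising $g$ and $h$. Up to this normalisation, $\mu(s)$ is the Riemann sum for $\mu_0(s)$ with mesh $q^{-1/2}$.

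For $|s| \le N$ the integrand is supported in a convex subset of $\R^4$ of diameter $O(N^2)$. On this set both the integrand and its gradient are bounded by $N^C$. Thus the Riemann sum differs from the integral by at most $N^C q^{-1/2}$. The same applies to the Riemann sums for $\|g_0\|_2^2$ and $\|h_0\|_2^2$. By Bertrand's postulate we may choose $q \le N^C$ so that $\mu(s) = \mu_0(s) + O(1/N)$, and~\eqref{eq:jump} follows. The bound $|\mu(s)| \le 1$ is the Cauchy--Schwarz inequality.
\end{proof}

We fix these objects, and let $D$ be the least even integer with $2^D > 2q$. Thus
\begin{equation}\label{eq:D}
 N^3 \le q \le e^D \le N^C .
\end{equation}

\subsection{A pair of lattices}

Write $D = 2k+2$. Given a basis $\mathbf b_1, \ldots, \mathbf b_D$ of $\Fq^D$ and its dual basis $\mathbf b_1^*, \ldots, \mathbf b_D^*$, define, for $u, v \in \Fq^2$,
\begin{align*}
 X_u & = q^{-1/2} \bigl\{ z \in \Z^D : z \bmod q \in u_1 \mathbf b_1 + u_2 \mathbf b_2 + \lin(\mathbf b_3, \ldots, \mathbf b_{k+2}) \bigr\} , \\
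 Y_v & = q^{-1/2} \bigl\{ z \in \Z^D : z \bmod q \in v_1 \mathbf b_1^* + v_2 \mathbf b_2^* + \lin(\mathbf b_{k+3}^*, \ldots, \mathbf b_D^*) \bigr\} .
\end{align*}
The unions $X = \bigcup_u X_u$ and $Y = \bigcup_v Y_v$ are lattices. We write $[x] = u$ if $x \in X_u$, and $[y] = v$ if $y \in Y_v$. Both $X_0$ and $Y_0$ have covolume $q^{-D/2} q^{D-k} = q$. The lattice dual to $X_0$ is $Y$, the lattice dual to $Y_0$ is $X$, and $e(x \cdot y) = e([x] \cdot [y] / q)$ for $x \in X$, $y \in Y$. The Poisson summation formula therefore reads
\begin{equation}\label{eq:poisson}
 \sum_{x \in X_u} G(x) = \frac1q \sum_{y \in Y} e(u \cdot [y] / q) \, \fourier G(y)
\end{equation}
for Schwartz functions $G$, and likewise with the roles of $X$ and $Y$ exchanged.

The following lemma is the usual random coding argument.

\begin{lemma}\label{lem:lattice}
The basis can be chosen so that all nonzero vectors of $X$ and $Y$ have length at least $\sqrt D / 20$.
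\end{lemma}

\begin{proof}
A ball of radius $r\sqrt D$ in $\R^D$ has volume at most $(2\pi e r^2)^{D/2}$. The unit cubes centred at the points $z \in \Z^D$ with $|z| \le \sqrt{qD}/20$ lie in a ball of radius $\sqrt{qD}/10$. Hence there are at most $2^{-D} q^{k+1}$ such points. Since $D < q$, each of them other than $0$ is nonzero modulo $q$.

Choose the basis uniformly at random. Then $q^{1/2} X$ and $q^{1/2} Y$ reduce modulo $q$ to uniformly distributed subspaces of codimension $k$. Each contains a given nonzero vector with probability at most $q^{-k}$. The assertion thus fails with probability at most $2 \cdot 2^{-D} q < 1$.
\end{proof}

From now on we use such a basis.

\subsection{Gaussian wave packets}

We call $\ph$ a \emph{packet} of width $\sigma$ centred at $z_0 \in \R^D$ if
\[
 |\ph(z)| = (2/\sigma^2)^{D/4} \exp(-\pi |z - z_0|^2 / \sigma^2) .
\]
Its phase is arbitrary, and $\|\ph\|_2 = 1$. Let $(z_j)$ be an $r$-separated family of points. Comparing volumes, we see that a ball of radius $mr$ contains at most $(2m+1)^D$ of them. In particular, if $r^2 \ge 100 D \sigma^2$, then
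\begin{equation}\label{eq:packing}
 \sum_{j' \ne j} \exp\Bigl(-\frac{\pi |z_j - z_{j'}|^2}{2\sigma^2}\Bigr) \le \sum_{m=1}^\infty (2m+3)^D e^{-150 D m^2} \le e^{-3D} .
\end{equation}

\begin{lemma}\label{lem:packets}
Let $\ph_j$ be packets of width $\sigma$ centred at $r$-separated points $z_j$, where $r^2 \ge 100 D \sigma^2$. Let $\ph_j^\circ$ equal $\ph_j$ in the open ball of radius $r/2$ about $z_j$, and zero elsewhere. Then, for $p = (p_j) \in \ell^2$,
\begin{equation}\label{eq:truncation}
 \Bigl\| \sum_j p_j (\ph_j - \ph_j^\circ) \Bigr\|_2 \le e^{-D} \|p\|_2 .
\end{equation}
If $\tilde\ph_j$ is another such family, with the same centres and a possibly different width, then
\begin{equation}\label{eq:pairing}
 \Bigl\langle \sum_j p_j \ph_j, \sum_j \tilde p_j \tilde\ph_j^\circ \Bigr\rangle = \sum_j p_j \overline{\tilde p_j} \, \langle \ph_j, \tilde\ph_j \rangle + O\bigl(e^{-D} \|p\|_2 \|\tilde p\|_2\bigr) .
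\end{equation}
\end{lemma}

\begin{proof}
Consider the Gram matrix of the functions $\ph_j - \ph_j^\circ$. Its diagonal entries are at most $2^{D/2} \exp(-\pi r^2 / (4\sigma^2)) \le e^{-3D}$. The other entries are bounded in modulus by $\langle |\ph_j|, |\ph_{j'}| \rangle$, which are exactly the terms of the first sum in~\eqref{eq:packing}. Schur's test gives~\eqref{eq:truncation}.

By~\eqref{eq:truncation} and the disjointness of the balls, the left-hand side of~\eqref{eq:pairing} equals $\sum_j p_j \overline{\tilde p_j} \langle \ph_j, \tilde\ph_j^\circ \rangle$, up to an admissible error. It remains to use $\|\tilde\ph_j - \tilde\ph_j^\circ\|_2 \le e^{-D}$.
\end{proof}

Fix the absolute constants $\eta = 10^{-6}$ and $\lambda = \sqrt{1 - \eta^2}$, and put
\[
 \Phi(z) = (2/\eta)^{D/4} e^{-\pi |z|^2 / \eta} , \qquad w(z) = q^{1/2} \fourier\Phi(z) = q^{1/2} (2\eta)^{D/4} e^{-\pi\eta |z|^2} .
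\]
Since $\fourier[w^2](y) = q e^{-\pi|y|^2/(2\eta)}$, formulae~\eqref{eq:poisson} and~\eqref{eq:packing} and Lemma~\ref{lem:lattice} give
\begin{equation}\label{eq:weights}
 \sum_{x \in X_u} w(x)^2 = 1 + O(e^{-D}) , \qquad \sum_{y \in Y_v} w(y)^2 = 1 + O(e^{-D})
\end{equation}
for all $u, v$. A ball of radius $m\sqrt D$ contains at most $(40m+1)^D$ points of either lattice. Together with $q \le e^D$, this yields
\begin{equation}\label{eq:crude}
 \sum_{x \in X} (1 + |x|) w(x) + \sum_{y \in Y} w(y) \le e^{CD} .
\end{equation}

The next identity expresses the basic property of the codes of~\cite{gkp}.

\begin{lemma}\label{lem:code}
For every function $\psi$ on $\Fq^2$,
\[
 \fourier^{-1} \Bigl[ \sum_{x \in X} \psi([x]) \, w(x) \, \Phi(\cdot - \lambda x) \Bigr] = \sum_{y \in Y} \check\psi([y]) \, w(y) \, \Phi(\cdot - \lambda y) .
\]
\end{lemma}

\begin{proof}
The value of the left-hand side at $z$ is $q^{-1/2} w(z) \sum_x \psi([x]) w(x) e(\lambda x \cdot z)$. Apply~\eqref{eq:poisson} with $G(x) = w(x) e(\lambda x \cdot z)$, for which $\fourier G(y) = q^{1/2} \Phi(y - \lambda z)$. We obtain $\sum_y \check\psi([y]) w(z) \Phi(y - \lambda z)$. Finally, $w(z) \Phi(y - \lambda z)$ is symmetric in $y$ and $z$, because $\eta^2 + \lambda^2 = 1$.
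\end{proof}

\subsection{The switch}

Put $b(t) = ((1 + \eta^2 t^2)/(2\eta))^{D/4}$.

\begin{proposition}\label{prop:switch}
There are functions $F_s^\theta \in L^2(\R^D)$, defined for $s \in \Z$ and $|\theta| \le 1/D$ and continuous in $\theta$, such that
\[
 \|F_s^\theta\|_2 \le 1 + C e^{-D} , \qquad \bigl\| |\xi| \, \fourier F_s^\theta \bigr\|_2 \le N^C ,
\]
and with the following property. Whenever $|t| \le \eta$ or $|t| \ge 1/\eta$, there are a function $a_t$ with $\|a_t\|_2 \le 1 + C e^{-D}$ and a real function $\rho_t$ on $\R^D$ such that
\[
 I(s,t,\theta) = \bigl\langle U_t F_s^\theta, \, a_t^{[\theta]} e(s\rho_t) \bigr\rangle
\]
satisfies, for all $s$ and $\theta$,
\begin{align}
 I(s,t,\theta) & = b(t)^{i\theta} \bigl( 1 + O(e^{-D} + D\theta^2/|t|) \bigr) && \text{if } |t| \ge 1/\eta , \label{eq:far} \\
 I(s,t,\theta) & = \mu(s) + O(e^{-D} + D|\theta|) && \text{if } |t| \le \eta . \label{eq:near}
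\end{align}
The functions $a_t(z)$ and $\rho_t(z)$ are jointly measurable in $z$ and $t$.
\end{proposition}

\begin{proof}
Let $p_x = g([x]) w(x)$ and $\Phi^\theta(\xi) = \Phi(\xi) e^{-\pi i \theta |\xi|^2/\eta}$, and define
\[
 \fourier F_s^\theta = \sum_{x \in X} p_x^{[\theta]} \, e\bigl(s\alpha([x])\bigr) \, \Phi^\theta(\cdot - \lambda x) .
\]
By~\eqref{eq:weights}, $\sum_x p_x^2 = 1 + O(e^{-D})$. The functions $\Phi^\theta(\cdot - \lambda x)$ are packets of width $\sqrt\eta$ with $\lambda\sqrt D/20$-separated centres, so~\eqref{eq:truncation} gives the bound for $\|F_s^\theta\|_2$. The second bound and continuity in $\theta$ follow from the triangle inequality, \eqref{eq:crude} and~\eqref{eq:D}.

\emph{Large times.} Let $|t| \ge 1/\eta$ and $\tau = \eta t$. By Galilean invariance,
\[
 U_t F_s^\theta = \sum_{x \in X} p_x^{[\theta]} \, e\bigl(s\alpha([x])\bigr) \, \ph_x^\theta , \qquad \ph_x^\theta(z) = e\bigl(\lambda x \cdot z - \tfrac12 t \lambda^2 |x|^2\bigr) \Psi^\theta(z - t\lambda x) ,
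\]
where
\[
 \Psi^\theta(z) = U_t \fourier^{-1} \Phi^\theta(z) = \frac{(2\eta)^{D/4}}{(1 + i\theta + i\tau)^{D/2}} \exp\Bigl( -\frac{\pi\eta|z|^2}{1 + i\theta + i\tau} \Bigr) .
\]
Here $\ph_x^\theta$ is a packet with $\sigma^2 = (1 + (\theta + \tau)^2)/\eta \le 5\eta t^2$, and the centres $t\lambda x$ are $r$-separated with $r = |t| \lambda \sqrt D / 20$. Thus Lemma~\ref{lem:packets} applies.

Set $a_t = \sum_x p_x (\ph_x^0)^\circ$. Let $\rho_t = \alpha([x])$ in the ball of radius $r/2$ about $t\lambda x$, and $\rho_t = 0$ outside these balls. The functions $(\ph_x^0)^{[\theta]}$ are packets too, so~\eqref{eq:pairing} gives
\[
 I(s,t,\theta) = \bigl\langle \Psi^\theta, (\Psi^0)^{[\theta]} \bigr\rangle + O(e^{-D}) .
\]
We have $|\Psi^0(z)| = b(t)^{-1} \exp(-\pi\eta|z|^2/(1+\tau^2))$, and
\[
 (1 + i\theta + i\tau)(1 - i\tau) \Bigl( \frac{1}{1 + i\theta + i\tau} + \frac{1}{1 - i\tau} - \frac{i\theta}{1 + \tau^2} \Bigr) = 2 + \frac{\theta^2}{1 + i\tau} .
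\]
Since $D$ is even, evaluation of the Gaussian integral leads to
\[
 \bigl\langle \Psi^\theta, (\Psi^0)^{[\theta]} \bigr\rangle = b(t)^{i\theta} \Bigl( 1 + \frac{\theta^2}{2(1 + i\tau)} \Bigr)^{-D/2} .
\]
As $D\theta^2 \le 1$, this proves~\eqref{eq:far}.

\emph{Small times.} Let $|t| \le \eta$. By Lemma~\ref{lem:code},
\[
 U_t F_s^0 = \sum_{y \in Y} \check\psi_s([y]) \, w(y) \, \ph_y , \qquad \ph_y = (U_t \Phi)(\cdot - \lambda y) .
\]
Now $\ph_y$ is a packet with $\sigma^2 = \eta + t^2/\eta \le 2\eta$, and Lemma~\ref{lem:packets} applies with $r = \lambda\sqrt D/20$. Set $a_t = \sum_y h([y]) w(y) \ph_y^\circ$. Let $\rho_t = \beta([y])$ in the ball of radius $r/2$ about $\lambda y$, and $\rho_t = 0$ outside these balls. By~\eqref{eq:pairing}, \eqref{eq:weights} and the Cauchy--Schwarz inequality,
\[
 I(s,t,0) = \sum_{y \in Y} \check\psi_s([y]) \, h([y]) \, e\bigl(-s\beta([y])\bigr) \, w(y)^2 + O(e^{-D}) = \mu(s) + O(e^{-D}) .
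\]

To pass to $\theta \ne 0$ we use the following fact, valid on any measure space. If $\|G\|_2 \le 2$ and $\|G\|_1 + \|G\|_\infty \le e^A$ with $A \ge 1$, then
\begin{equation}\label{eq:entropy}
 \|G^{[\theta]} - G\|_2 \le |\theta| \, \bigl\| G \log|G| \bigr\|_2 \le C A |\theta| .
\end{equation}
Indeed, $|\log|G|| \le 2A$ where $|G| \ge e^{-2A}$, and elsewhere $|G|^2 \log^2|G| \le C |G|^{3/2} \le C e^{-A} |G|$.

By~\eqref{eq:crude}, estimate~\eqref{eq:entropy} applies with $A = CD$ both to $a_t$ and to the sequence $(p_x)$. In addition, $\|\Phi^\theta - \Phi\|_2 \le C |\theta| \, \| |\xi|^2 \Phi \|_2 \le CD|\theta|$. Using~\eqref{eq:truncation} to replace the packets in $\fourier F_s^\theta$ and $\fourier F_s^0$ by their disjoint truncations, we conclude that
\[
 \|F_s^\theta - F_s^0\|_2 + \|a_t^{[\theta]} - a_t\|_2 \le C (e^{-D} + D|\theta|) .
\]
This gives~\eqref{eq:near}.
\end{proof}

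\section{Proof of Proposition~\ref{prop:main}}
\label{sec:main}

\subsection{Many switches}

Put $L = 2/\eta$ and $d_0 = (2N^2+1) D$. We write points of $\R^{d_0}$ as $z = (z_j)_{|j| \le N^2}$, with $z_j \in \R^D$. All sums and products over $j$ in this subsection have this range. For $l \in \Z$ let
\[
 W_l^\theta(z,t) = \prod_j \bigl( U_{t - Lj} F_{l-j}^\theta \bigr)(z_j) .
\]
Then $W_l^\theta(\cdot, t) = U_t W_l^\theta(\cdot, 0)$, where $U_t$ now acts on $\R^{d_0}$.

For integers $|\kappa| \le N$ let $E_\kappa = [L\kappa - \eta, L\kappa + \eta]$, and let $E$ be the union of these intervals. If $t \in E_\kappa$ and $j \ne \kappa$, then $|t - Lj| \ge |j - \kappa|/\eta$. Thus the switch number $\kappa$ is in the small-time regime, and all the others are in the large-time regime. For $t \in E_\kappa$ we define
\[
 a(z,t) = \prod_j a_{t-Lj}(z_j) \, e\bigl((\kappa - j) \rho_{t-Lj}(z_j)\bigr) , \qquad \rho(z,t) = \sum_j \rho_{t-Lj}(z_j) ,
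\]
and we let $a = 0$ for $t \notin E$. Since $e^{-D} \le N^{-3}$, Proposition~\ref{prop:switch} implies that
\begin{equation}\label{eq:norms}
 \|W_l^\theta(\cdot,t)\|_2 \le 2 , \qquad \|a(\cdot,t)\|_2 \le 2 , \qquad \bigl\| |\xi| \, \fourier[W_l^\theta(\cdot,t)] \bigr\|_2 \le N^C .
\end{equation}

Let $t \in E_\kappa$ and $|\theta| \le \eps/\log N$, where $\eps$ is a small absolute constant. Put $B(t) = \prod_{j \ne \kappa} b(t - Lj)$. The errors in~\eqref{eq:far}, summed over $j \ne \kappa$, amount to $O(N^2 e^{-D} + D\theta^2 \log N)$. Hence, by~\eqref{eq:far}, \eqref{eq:near} and~\eqref{eq:D},
\begin{equation}\label{eq:product}
\begin{aligned}
 \bigl\langle W_{\kappa+s}^\theta, \, a^{[\theta]} e(s\rho) \bigr\rangle_{L^2(dz)} & = \prod_j I(\kappa + s - j, \, t - Lj, \, \theta) \\
 & = B(t)^{i\theta} \mu(s) + O(\eps + N^{-1}) .
\end{aligned}
\end{equation}

We claim that
\begin{equation}\label{eq:volume}
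 |\log B(t) - \log B(0)| \le CD , \qquad t \in E .
\end{equation}
This is the reason for including the switches with $|j| > N$. Put $G(y) = \sum_j \log(1 + (y - 2j)^2)$, and write $\eta t = 2\kappa + y$ with $|y| \le 1$. The term omitted from $B(t)$ contributes $O(1)$ to $G(\eta t)$, so it is enough to show that $G(2\kappa + y) - G(0) = O(1)$.

The sum $G(2\kappa + y)$ arises from $G(y)$ by removing $|\kappa| \le N$ terms and adding $|\kappa|$ others. Each of these terms equals $\log(4N^4) + O(1/N)$, so the difference is $O(1)$. Next, $G$ is even and $|G''| \le C \sum_j (1 + j^2)^{-1} \le C$ on $[-1,1]$. Hence $G(y) - G(0) = O(1)$, and the claim follows.

Let $V_l^\theta(\cdot,t)$ be the Fourier projection of $B(0)^{-i\theta} W_l^\theta(\cdot,t)$ onto the ball $|\xi| \le \Xi$. By~\eqref{eq:norms}, we can choose $\Xi \in [N, N^C]$ so that this projection changes the function by at most $1/N$ in $L^2(dz)$. We now fix $\eps$ small enough. Formulae~\eqref{eq:product} and~\eqref{eq:volume} then give
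\begin{equation}\label{eq:key}
 \Bigl| \bigl\langle V_{\kappa+s}^\theta, \, a^{[\theta]} e(s\rho) \bigr\rangle_{L^2(dz)} - \mu(s) \Bigr| \le \frac{1}{24}
\end{equation}
for all $t \in E_\kappa$, $s \in \Z$ and $|\theta| \le \eps/\log N$.

\subsection{Parabolic shells}

Fix a real Schwartz function $\chi_0$ on $\R$ such that $\chi_0 \ge 1$ on $[-1,1]$ and $\fourier\chi_0$ is supported in $[-\frac18, \frac18]$. Put $\chi(t) = \chi_0(t/(LM))$, so that $\chi \ge 1$ on $E$. For $k = 1, \ldots, M$ define
\[
 f_k^\theta(z,t) = \chi(t) \, e\Bigl(\frac{kt}{LM}\Bigr) \frac1M \sum_{|l| \le 2N} e\Bigl(-\frac{kl}{M}\Bigr) V_l^\theta(z,t) , \qquad f^\theta = \sum_{k=1}^M f_k^\theta .
\]
The Fourier transform of $f_k^\theta$ on $\R^{d_0+1}$ is supported in
\[
 \Omega_k = \bigl\{ (\xi,\tau) : |\xi| \le \Xi , \ \bigl| LM(\tau + \tfrac12|\xi|^2) - k \bigr| \le \tfrac18 \bigr\} .
\]
These sets are disjoint. Parseval's identity on $\Z/M\Z$ and~\eqref{eq:norms} therefore give
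\begin{equation}\label{eq:sizes}
 \|f^\theta\|_2^2 \le 4 \|\chi\|_2^2 \le CN , \qquad \|a\|_2^2 \le 4|E| \le CN .
\end{equation}
Fourier inversion on $\Z/M\Z$ gives
\begin{equation}\label{eq:inversion}
 \chi(t) V_l^\theta(z,t) = \sum_{k=1}^M e\Bigl(\frac{k(l - t/L)}{M}\Bigr) f_k^\theta(z,t) , \qquad |l| \le 2N .
\end{equation}

Let
\[
 H(y) = \sum_{0 < |s| < N} \frac1s \Bigl(1 - \frac{|s|}{N}\Bigr) e(sy) .
\]
This is a Fej\'er mean of the periodic function equal to $i\pi(1 - 2y)$ on $(0,1)$. Hence $|H| \le \pi$, and the variation of $H$ over a period is at most $4\pi$. Denote by $Q_k$ the Fourier projection onto $\Omega_k$. We define a bounded linear operator on $L^2(\R^{d_0+1})$ by
\[
 Tf(z,t) = \frac{1}{\chi(t)} \sum_{k=1}^M e\Bigl(\frac{k(\kappa - t/L)}{M}\Bigr) H\Bigl(\frac kM - \rho(z,t)\Bigr) Q_k f(z,t) , \qquad t \in E_\kappa ,
\]
and $Tf = 0$ for $t \notin E$. The coefficients of $Q_k f$ are bounded and have bounded variation in $k$, uniformly in $(z,t)$ and $N$. Summation by parts yields
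\begin{equation}\label{eq:abel}
 |Tf| \le C \max_{1 \le k \le M} |Q_1 f + \ldots + Q_k f| .
\end{equation}

On the other hand, by~\eqref{eq:inversion},
\[
 Tf^\theta = \sum_{0 < |s| < N} \frac1s \Bigl(1 - \frac{|s|}{N}\Bigr) e(-s\rho) \, V_{\kappa+s}^\theta , \qquad t \in E_\kappa .
\]
We pair this with $a^{[\theta]}$, group the terms $s$ and $-s$, and apply~\eqref{eq:key} and~\eqref{eq:jump}:
\[
 \re \langle Tf^\theta, a^{[\theta]} \rangle \ge \frac{|E|}{12} \sum_{s=1}^{N-1} \Bigl(\frac1s - \frac1N\Bigr) \ge c N \log N , \qquad |\theta| \le \frac{\eps}{\log N} .
\]
Together with~\eqref{eq:sizes}, this proves that
\begin{equation}\label{eq:T}
 \|T\|_{L^2 \to L^2} \ge c \log N , \qquad \|T\|_{L^2 \to L^{2,\infty}} \ge c \sqrt{\log N} .
\end{equation}
The first bound uses only $\theta = 0$. The second follows from Lemma~\ref{lem:weak}, with $W = \eps^{-1} \log N$.

\subsection{Spherical shells}

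Let $\Lambda = (2LM\Xi^2)^2 \le N^C$, and consider the affine change of frequency variables
\[
 \zeta = \Bigl( \sqrt{LM/2} \, \xi , \ \sqrt\Lambda + \frac{LM\tau}{2\sqrt\Lambda} \Bigr) .
\]
On $\Omega_k$ we have $|\tau| \le \Xi^2$, and hence
\[
 \bigl| |\zeta|^2 - \Lambda - k \bigr| \le \bigl| LM(\tau + \tfrac12|\xi|^2) - k \bigr| + \frac{(LM\tau)^2}{4\Lambda} \le \frac{3}{16} .
\]
In physical space this change is a linear substitution followed by a modulation. It does not affect operator norms from $L^2$ to $L^2$ or to $L^{2,\infty}$. For functions with spectrum in $\bigcup_k \Omega_k$, it turns $Q_1 + \ldots + Q_k$ into $S_{R_k}$. Since $T = T(Q_1 + \ldots + Q_M)$, estimates~\eqref{eq:abel} and~\eqref{eq:T} prove the assertion of Proposition~\ref{prop:main} in dimension $d_0 + 1$, which is less than $N^3$.

Finally, let $d > d_0 + 1$. Take $\phi = S_{1/4} \ind_A$, where $A$ is a large cube in $\R^{d - d_0 - 1}$. As $\|\phi - \ind_A\|_2^2 = o(|A|)$, we may assume that $|\{|\phi| > \frac12\}| \ge \frac12 \|\phi\|_2^2$. Tensoring with $\phi$ increases $|\zeta|^2$ by at most $\frac{1}{16}$. For the functions $f$ just considered we thus have $f \otimes \phi \in \mathscr H$ and $\mathscr S(f \otimes \phi) = \mathscr S f \otimes |\phi|$. Consequently, $\|\mathscr S(f \otimes \phi)\|_2 = \|\mathscr S f\|_2 \|\phi\|_2$ and $\|\mathscr S(f \otimes \phi)\|_{2,\infty} \ge \frac13 \|\mathscr S f\|_{2,\infty} \|\phi\|_2$. This completes the proof. \qed

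\section{Proof of Theorem~\ref{thm:riesz}}
\label{sec:riesz}

\subsection{The lower bound}

The symbol of $R^{(P)}$ is bounded and nonzero almost everywhere, so the functions $R^{(P)} f$, with $f$ Schwartz, are dense in $L^2(\R^d)$. By~\eqref{eq:symbol}, for all $s_1, \ldots, s_M > 0$ and $F \in L^2(\R^d)$ we have
\begin{equation}\label{eq:multiplier}
 \Bigl\| \max_{1 \le k \le M} \bigl| \fourier^{-1} [ m_{d,n}(2\pi s_k |\cdot|) \, \fourier F ] \bigr| \Bigr\|_2 \le K_n \|F\|_2 .
\end{equation}

We first find the limit of the symbol as $d \to \infty$. Since $m_{d,n}(0) = 1$, the power series of the Bessel function (Eq.~10.2.2 in~\cite{nist}) and the substitution $t = \sqrt{2dv}$ give
\[
 1 - m_{d,n}(\sqrt{2du}) = \frac{(\frac d2)^{n/2} \Gamma(\frac{d+n}{2})}{\Gamma(\frac n2) \Gamma(\frac d2 + n)} \int_0^u v^{n/2-1} \sum_{j=0}^\infty \frac{(\frac d2)^j \, \Gamma(\frac d2 + n)}{\Gamma(\frac d2 + n + j)} \, \frac{(-v)^j}{j!} \, dv .
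\]
By dominated convergence, $m_{d,n}(\sqrt{2du})$ tends to $\pr(Z > u)$, locally uniformly in $u \ge 0$. Here $Z$ has the gamma distribution with mean and variance $\frac n2$.

Let $N$, $M$, $R_k$ and $\mathscr H$ be as in Proposition~\ref{prop:main}, and recall that $R_k$ does not depend on $d$. Choose $s_k = \sqrt{dn}/(2\pi R_k)$. Then
\[
 \lim_{d \to \infty} m_{d,n}(2\pi s_k r) = \pr\bigl(2Z/n > r^2/R_k^2\bigr) ,
\]
locally uniformly in $r$. If $r = |\zeta|$ and $\zeta$ lies in one of the shells that define $\mathscr H$, then $|r^2 - R_k^2| \ge \frac14$. By Chebyshev's inequality, the limit differs from $\ind_{\{r < R_k\}}$ by at most $32 R_k^4/n \le N^C/n$.

For large $n$ take $N = \lfloor n^c \rfloor$, with $c$ so small that this error is at most $1/(2M)$. If $d$ is large enough, the $k$th multiplier in~\eqref{eq:multiplier} then differs from $S_{R_k}$ by at most $1/M$ in the operator norm on $\mathscr H$. Hence
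\[
 c \log N \le \|\mathscr S\|_{\mathscr H \to L^2} \le K_n + 1 .
\]
Since $K_n \ge 1$ for all $n$, the lower bound follows.

\subsection{The upper bound}

We use the Mellin transform method of Cowling~\cite{cowling}. Put $a = \frac n2$ and $b = \frac{d+n}{2} \ge a + 1$, and let
\[
 G(u) = m_{d,n}(2\sqrt u) - e^{-u/(ab)} .
\]
This continuous function decays like a power of $u$ at $0$ and at $\infty$. Integration by parts and Eq.~10.22.43 in~\cite{nist} give
\[
 \tilde G(y) := \int_0^\infty G(u) u^{iy} \, \frac{du}{u} = \frac{1}{iy} \biggl( \frac{\Gamma(a + iy) \Gamma(b)}{\Gamma(a) \Gamma(b - iy)} - (ab)^{iy} \Gamma(1 + iy) \biggr) .
\]
For $|y| \le 1$ we have $\Gamma(x + iy)/\Gamma(x) = x^{iy} e^{O(|y|)}$, uniformly in $x \ge \frac12$ (see Eq.~5.11.2 in~\cite{nist}). Thus $|\tilde G(y)| \le C$ in this range.

Next, $|\Gamma(x + iy)|/\Gamma(x)$ is a nondecreasing function of $x > 0$ (Eq.~5.8.3 in~\cite{nist}). Replacing $b$ by $a + 1$, we see that the quotient of gamma functions above has modulus at most $a/|a + iy|$. It follows that
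\[
 \int_\R |\tilde G(y)| \, dy \le C + 2 \int_1^\infty \frac{a}{y \, |a + iy|} \, dy \le C \log(n+1) .
\]

Let $F = R^{(P)} f$ and $F_y = \fourier^{-1}[|\xi|^{-2iy} \fourier F]$. By~\eqref{eq:symbol} and Mellin inversion,
\[
 R_*^{(P)} f \le \sup_{t > 0} |e^{t\Delta} F| + \frac{1}{2\pi} \int_\R |\tilde G(y)| \, |F_y| \, dy .
\]
The first term has $L^2$ norm at most $C\|F\|_2$, by Stein's maximal theorem (Chapter~III in~\cite{stein:topics}). Since $\|F_y\|_2 = \|F\|_2$, Minkowski's inequality completes the proof. \qed

\section{Almost everywhere divergence}
\label{sec:divergence}

In this section we prove Theorem~\ref{thm:divergence}. We combine the weak-type part of Proposition~\ref{prop:main} with periodisation, as in~\cite{kt}, and with the randomisation behind Stein's maximal principle~\cite{stein:limits}. We write $\Sigma_* F = \sup_m |\Sigma_m F|$, also on finite-dimensional tori.

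\subsection{Trigonometric polynomials}

\begin{lemma}\label{lem:block}
For every $j \ge 1$ there is a trigonometric polynomial $G_j$ with mean zero, on a torus of some finite dimension, such that $\|G_j\|_2 \le 2^{-j}$ and $|\{\Sigma_* G_j > j\}| \ge \frac14$.
\end{lemma}

\begin{proof}
Let $A = j \, 2^{j+1}$. Proposition~\ref{prop:main} provides $N$, $d$, $f \in \mathscr H$ and $y > 0$ such that $y^2 |\{\mathscr S f > y\}| > A^2 \|f\|_2^2$. This strict inequality is stable under small perturbations of $f$ in $L^2$. After mollifying $\fourier f$, we may assume that $\fourier f$ is smooth, has compact support, and vanishes near the spheres of radii $R_k$. Then $f$ and all $S_{R_k} f$ are Schwartz functions.

For $t > 0$, the function $F(x) = \sum_{\nu \in \Z^d} f(t(x + \nu))$ is a trigonometric polynomial on $\T^d$ with coefficients $t^{-d} \fourier f(\nu/t)$. The analogous periodisations of $S_{R_k} f$ are among its spherical partial sums. As $t \to \infty$, we have $t^d \|F\|_2^2 \to \|f\|_2^2$ and, by Fatou's lemma, $\liminf t^d |\{\Sigma_* F > y\}| \ge |\{\mathscr S f > y\}|$. Fix $t$ so large that $\delta = |\{\Sigma_* F > y\}|$ satisfies $y^2 \delta > A^2 \|F\|_2^2$.

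Let $r = \lceil 1/\delta \rceil$, and put $G = \sum_{l=1}^r e(z_l) F(x_l)$, where $z_l \in \T$ and $x_l \in \T^d$ are independent variables. Then $G$ has mean zero, $\|G\|_2^2 = r \|F\|_2^2 \le 2y^2/A^2$, and
\[
 \Sigma_{m+1} G = \sum_{l=1}^r e(z_l) \, \Sigma_m F(x_l) .
\]
With probability $1 - (1-\delta)^r \ge \frac12$ there are $l$ and $m$ such that $|\Sigma_m F(x_l)| > y$. In that case $|\Sigma_{m+1} G| > y$ either at the given point or after replacing $z_l$ by $z_l + \frac12$. Thus $|\{\Sigma_* G > y\}| \ge \frac14$, and $G_j = jG/y$ has the required properties.
\end{proof}

\subsection{The infinite-dimensional torus}

Place the polynomials $G_j$ on disjoint groups of coordinates of $\T^\infty$. Multiplying $G_j$ by a character of one more coordinate shifts all the values $|\nu|^2$ in its spectrum by the same amount, and does not change $\Sigma_* G_j$. We may therefore assume that these values lie in disjoint intervals, arranged in increasing order.

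Let $f = \sum_j G_j \in L^2(\T^\infty)$. Every partial sum of $G_j$ is a difference of two partial sums of $f$, so $\Sigma_* G_j \le 2 \Sigma_* f$. The events $\{\Sigma_* G_j > j\}$ are independent and have probability at least $\frac14$. By the Borel--Cantelli lemma, $\Sigma_* f = \infty$ almost everywhere. This proves part~(a).

\subsection{Wiener chaos}

Let $G = G_j$ be defined on $\T^d$, with spectrum in $1 \le |\nu|^2 \le m_0$. Let $Z$ be a standard Gaussian vector in $\R^d$, and put $G^t = G(tZ/(2\pi))$ for $t > 0$. By the generating function of the Hermite polynomials, the component of $e^{it\nu \cdot Z}$ in the $k$th Wiener chaos has squared norm
\[
 e^{-t^2|\nu|^2} (t^2|\nu|^2)^k / k! \, .
\]
These numbers form a Poisson distribution with mean and variance $t^2|\nu|^2$. Put $k_m = \lfloor t^2(m + \frac12) \rfloor$. By Chebyshev's inequality,
\[
 \lim_{t \to \infty} \bigl\| \Pi_{k_m} G^t - (\Sigma_m G)^t \bigr\|_2 = 0 , \qquad m = 0, 1, \ldots, m_0 .
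\]
Furthermore, the law of $tZ/(2\pi)$ modulo $\Z^d$ converges in total variation to the uniform distribution, and $\Sigma_0 G = 0$. Hence, for all large $t$, the polynomial $H_j = (\Pi_{k_{m_0}} - \Pi_{k_0}) G^t$ satisfies
\[
 \|H_j\|_2 \le 2^{1-j} , \qquad \pr\Bigl( \sup_k |\Pi_k H_j| > j - 1 \Bigr) \ge \tfrac15 .
\]
The chaos components of $H_j$ have orders in $(k_0, k_{m_0}]$. Choosing $t = t_j$ inductively, we make these ranges disjoint and increasing in $j$. We also let different $H_j$ depend on disjoint groups of Gaussian coordinates. The argument used for part~(a) now shows that $f = \sum_j H_j$ has the property stated in part~(b). \qed

\appendix

\section{A criterion for weak-type lower bounds}
\label{sec:weak}

Here we prove the result used in~\eqref{eq:T}. Averaging over $\theta$ localises a test function to a set on which the logarithm of its modulus varies by about $W$.

\begin{lemma}\label{lem:weak}
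Let $T$ be a bounded linear operator on $L^2(\R^d)$, let $a \in L^2(\R^d)$ be nonzero, and let $W \ge 1$ and $A, B > 0$. Suppose that $\theta \mapsto f^\theta$ is a continuous map into $L^2(\R^d)$ such that
\[
 \|f^\theta\|_2 \le B , \qquad \re \langle T f^\theta, a^{[\theta]} \rangle \ge A B \|a\|_2 , \qquad |\theta| \le 1/W .
\]
Then $\|T\|_{L^2 \to L^{2,\infty}} \ge c A W^{-1/2}$.
\end{lemma}

\begin{proof}
Denote the norm in question by $K$, and let $\omega(\theta) = W(1 - W|\theta|)_+$. For $y \in \R$ put
\[
 F_y = \int_\R \omega(\theta) e^{-i\theta y} f^\theta \, d\theta , \qquad G_y = \int_\R \omega(\theta) e^{-i\theta y} a^{[\theta]} \, d\theta .
\]
Since $\int \omega^2 = 2W/3$, Plancherel's theorem for $L^2$-valued functions gives
\begin{equation}\label{eq:plancherel}
 \re \int_\R \langle TF_y, G_y \rangle \, dy \ge c W A B \|a\|_2 , \qquad \int_\R \|F_y\|_2^2 \, dy \le C W B^2 .
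\end{equation}

Let $E_k = \{e^k < |a| \le e^{k+1}\}$ and $\pi_k(y) = (1 + |k - y|/W)^{-2}$ for $k \in \Z$. We have
\[
 G_y = a \, \frac{\sin^2 u}{u^2} , \qquad u = \frac{\log|a| - y}{2W} ,
\]
so $|G_y| \le C e^k \pi_k(y)$ on $E_k$. The weak-type inequality implies that $\int_{E_k} |TF_y| \le 2K \|F_y\|_2 |E_k|^{1/2}$. As $\sum_k \pi_k(y) \le CW$, the Cauchy--Schwarz inequality yields
\[
 |\langle TF_y, G_y \rangle| \le C K \|F_y\|_2 \Bigl( W \sum_k e^{2k} |E_k| \, \pi_k(y) \Bigr)^{1/2} .
\]
We integrate over $y$ and apply the Cauchy--Schwarz inequality once more. Using $\int \pi_k = 2W$, $\sum_k e^{2k} |E_k| \le \|a\|_2^2$ and~\eqref{eq:plancherel}, we arrive at
\[
 c W A B \|a\|_2 \le C K W^{3/2} B \|a\|_2 ,
\]
which is the desired estimate.
\end{proof}

\end{document}
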